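# The generic Torelli theorem for hypersurfaces whose degree divides the number of variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general hypersurface of degree $d\ge 3$ in $\mathbb P^{N-1}$ with $d\mid N$ is determined by its rational Hodge structure, except for plane cubics, quartic surfaces and cubic fourfolds. This was known for quintic threefolds and for sufficiently large $d$, and it was the last open case of the generic Torelli problem for hypersurfaces. We show that the first-order variation of Hodge structure already determines the hypersurface, on a Zariski neighbourhood of the Fermat point.

## 1. Introduction

We work over $\mathbb C$. Let $S=\mathbb C[x_1,\dots,x_N]$, $V=S_1$ and $d\ge3$. Let $U\subset S_d$ be the set of forms $f$ defining a smooth hypersurface $X_f\subset\mathbb P^{N-1}$. Write $J^f$ for the Jacobian ideal and $R^f=S/J^f$ for the Jacobian ring.

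We say that *generic Torelli holds* for $(d,N)$ if, for very general $f\in U$ and every $g\in U$, an isomorphism of Hodge structures
$$H^{N-2}_{\rm prim}(X_g,\mathbb Q)\cong H^{N-2}_{\rm prim}(X_f,\mathbb Q)$$
implies that $X_g$ and $X_f$ are projectively equivalent.

### Previous results

Let $N\ge 4$ and exclude cubic surfaces.

* Following Carlson and Griffiths [CG], Donagi [Do] proved generic Torelli outside three series: $d\mid N$; $d=4$ with $N\equiv2 \pmod 4$; and $d=6$ with $N\equiv 3\pmod 6$.
* Cox and Green [CoG] settled the sextic series. The quartic series was settled by Voisin [V3] for large $N$, and by Lin and Zhang [LZ] for all $N$.
* For $d\mid N$, Voisin treated quintic threefolds [V2] and all sufficiently large $d$ [V3].

Each degree below Voisin's threshold thus leaves an infinite series of open cases. The problem for these degrees, with $N\geq 2d$, is Question 1.6 of [LZ], where cubic sevenfolds and quartic sixfolds are singled out.

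When $d\mid N$, the infinitesimal variation of Hodge structure (IVHS) sees only the subring $\bigoplus_jR^f_{jd}$, so Donagi's symmetrizer construction cannot lower the degree. The proof in [V3] uses higher-order variations instead. Whether the IVHS determines a general $f$ is left open there, even for large $d$. Apart from the quintic threefold, the known results in this direction were rigidity [V3, §1.2] and finiteness [LZ] statements.

### New results

Throughout the paper we assume
$$d\ge 3,\qquad d\mid N,\qquad (d,N)\notin\{(3,3),(3,6),(4,4),(5,5)\}.\tag{H}$$
Let $f_0=x_1^d+\dots+x_N^d$.

**Theorem A.** *Assume (H). There is a Zariski open neighbourhood $U^\circ\subset U$ of $f_0$ with the following property. Let $f\in U^\circ$ and $g\in U$. Let $\phi_1:R^g_d\to R^f_d$ and $\phi_2:R^g_{2d}\to R^f_{2d}$ be linear isomorphisms with*
$$\phi_2(PQ)=\phi_1(P)\phi_1(Q)\qquad(P,Q\in R^g_d).$$
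*Then $\phi_1$ is induced by a linear change of variables taking $J^g$ to $J^f$. In particular, $X_g$ and $X_f$ are projectively equivalent.*

**Theorem B.** *Generic Torelli holds for every $(d,N)$ satisfying (H).*

Together with [V2], this covers Calabi–Yau hypersurfaces in every dimension at least three. Combining Theorem B with the results listed above gives the full answer.

**Corollary C.** *For $d\ge3$ and $N\ge4$, generic Torelli holds except for cubic surfaces, quartic surfaces and cubic fourfolds.*

Quartic surfaces and cubic fourfolds satisfy the Torelli theorem for integral polarized Hodge structures [PS, V1]. So the usual period map is generically injective in all these cases except cubic surfaces.

Lin and Zhang prove that a positive answer to their Question 1.6 implies the following statement about *all* smooth hypersurfaces; see the paragraph after that question in [LZ].

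**Corollary D.** *Let $d\geq3$ and $N=md$, with $m\ge2$ and $(d,N)\ne(3,6)$. Two smooth hypersurfaces of degree $d$ in $\mathbb P^{N-1}$ whose Kuznetsov components are equivalent as dg categories are projectively equivalent.*

The preprint [LZ] is used only for these two corollaries.

### Method

The starting point is Movasati's method [Mo] for bounding the codimension of Hodge loci. He expresses the problem as a determinantal condition on the IVHS. By properness, it suffices to exclude this condition at the Fermat point. There it becomes a question about monomials, which he answers by counting divisors of a monomial.

We apply this method to a hypothetical second polynomial structure on $R^f_d$, in place of a Hodge class. Such a structure gives a large matrix with entries in $R^f_d$ satisfying two determinantal conditions. Properness comes from geometric invariant theory (§3). At the Fermat point we classify these matrices in two ways.

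* For $d=3$ we prove a sharp rank inequality (§4), modelled on Lovász's spectral proof of the Erdős–Ko–Rado theorem [Lo].
* For $d\geq4$ we combine Movasati's divisor count with the Clements–Lindström theorem (§5).

## 2. Preliminaries

Put $e=d-2$ and $\sigma=Ne$. By (H), $N\ge6$ and $\sigma\ge3d$. The numbers $r_j=\dim R^f_j$ do not depend on $f\in U$. We put $w=r_{d-1}$.

By Macaulay's theorem, the pairings $R^f_j\times R^f_{\sigma-j}\to R^f_\sigma\cong\mathbb C$ are perfect. Hence:

**(M)** If $a\in R^f_i$, $i+j\le\sigma$ and $aR^f_j=0$, then $a=0$.

The Koszul cochain complex of $x_1,\dots,x_N$ on $R^f$ has $p$-th cohomology $\operatorname{Tor}^S_{N-p}(R^f,\mathbb C)$. Since $R^f$ is a complete intersection of forms of degree $d-1$, the complex is exact at $R^f_j\otimes\wedge^p\mathbb C^N$ unless $j=(N-p)e$. As $(N-2)e>d$, we obtain the following, for any basis $x_1,\dots,x_N$ of $V$.

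**(K1)** If $1\le j\le d$ and $a_1,\dots,a_N\in R^f_j$ satisfy $x_ia_l=x_la_i$ for all $i,l$, then $a_i=x_ih$ for a unique $h\in R^f_{j-1}$.

**(K2)** If $q_{ij}=-q_{ji}\in R^f_2$ satisfy $x_lq_{ij}+x_iq_{jl}+x_jq_{li}=0$, then $q_{ij}=x_j\ell_i-x_i\ell_j$ for some $\ell_i\in V$.

**Lemma 2.1.** *Let $g\in U$, and let $L\subset V$ have dimension $j\geq1$. The space $\{h\in R^g_{d-1}:Lh=0\}$ has dimension at most $N-1$ if $j=1$, and at most $1$ if $(d,j)=(3,2)$. In all other cases it is zero.*

*Proof.* This space is dual to $(R^g/LR^g)_{\sigma-d+1}$. The partial derivatives of $g$ have no common zero on the projective subspace defined by $L$. So $R^g/LR^g$ is a quotient of a complete intersection of $N-j$ forms of degree $d-1$ in $N-j$ variables. The latter has socle degree $(N-j)e$, so its dimension in degree $\sigma-d+1$ equals its dimension in degree $d-1-je$. ∎

From now on
$$R=R^{f_0}=S/(x_1^{e+1},\dots,x_N^{e+1}).$$
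A monomial is *reduced* if all its exponents are at most $e$. The reduced monomials form a basis of $R$. The torus $T=(\mathbb C^*)^N$ acts on $R$, and the *weight* of a monomial is its exponent vector in $\mathbb Z^N=\bigoplus\mathbb Z\varepsilon_i$.

We need one instance of Donagi's symmetrizer lemma.

**Lemma 2.2.** *If a linear map $\eta:R_{d-1}\to R_{d+1}$ satisfies $\eta(h)h'=\eta(h')h$ for all $h,h'$, then $\eta$ is multiplication by an element of $R_2$.*

*Proof.* We may assume that $\eta\neq0$ is homogeneous of some weight $\chi$. Choose a monomial $h$ with $\eta(h)\ne0$. Since $\sigma\ge3d-2$, for each $a$ there is a monomial $h'$ of degree $d-1$, not involving $x_a$, with $\eta(h)h'\ne0$. Then $\eta(h')\ne0$, so the $a$-th coordinate of $\chi$ is nonnegative.

Thus $q=x^\chi$ is a quadratic monomial, and $\eta(h)=c_hqh$ for all monomials $h$. Suppose that $qh\neq0$, $qh'\ne0$ and $h/h'=x_a/x_b$. Since $\sigma\geq 2d+1$, there is a monomial $h''$ of degree $d-1$ with $q\operatorname{lcm}(h,h')h''\ne0$. Hence $c_h=c_{h''}=c_{h'}$. Such exchanges connect all $h$ with $qh\ne0$, so $c_h$ is constant on them. ∎

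## 3. Frames and reduction to the Fermat point

**Definition.** A *frame* of $R^f$ is a vector space $W$ of dimension $w$, together with an $N$-dimensional subspace $E\subset\operatorname{Hom}(W,R^f_d)$, such that:

* **(F1)** $(yu)(y'u')=(yu')(y'u)$ in $R^f_{2d}$ for all $y,y'\in E$ and $u,u'\in W$.
* **(F2)** The multiplication map $E\otimes R^f_d\to\operatorname{Hom}(W,R^f_{2d})$ has rank at most $r_{d+1}$.

The frame is *standard* if there are isomorphisms $\alpha:E\to V$ and $\beta:W\to R^f_{d-1}$ with $yu=\alpha(y)\beta(u)$.

Put $k=N$ if $d=3$, and $k=2$ if $d\ge4$. A $k$-dimensional subspace $L\subset E$ is *semistable* if
$$\dim\bigcap_{y\in L'}\ker y\le w\Big(1-\frac{\dim L'}k\Big)\quad\text{for every subspace }L'\subset L.\tag{3.1}$$
The frame is *admissible* if such an $L$ exists.

Let $v_1,\dots,v_k$ be the standard basis of $\mathbb C^k$. A basis $y_1,\dots,y_k$ of a semistable $L$ embeds $W$ in $\mathbb C^k\otimes R^f_d$ by $u\mapsto\sum v_i\otimes y_iu$. Condition (3.1) is exactly the Hilbert–Mumford criterion for this point of the Grassmannian to be $\mathrm{SL}_k$-semistable.

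**Theorem 3.1.** *There is a Zariski open neighbourhood $U^\circ$ of $f_0$ such that, for $f\in U^\circ$, every admissible frame of $R^f$ is standard.*

Call a frame of the Fermat ring $R$ *special* if it has a semistable subspace with a basis $y_1,\dots,y_k$ satisfying the following two conditions.

* **(G)** $E$ and $W$ are graded by a lattice containing $\mathbb Z^N$, evaluation $E\otimes W\to R_d$ preserves weights, and each $y_i$ is homogeneous. We write $\chi_i$ for the weight of $y_i$.
* **(B)** Give $\mathbb C^k\otimes R_d$ the Hermitian form for which the vectors $v_i\otimes m$, with $m$ a reduced monomial, are orthonormal. Then the orthogonal projector $\Pi$ onto $W$ has partial trace $\frac wk I_k$ over $R_d$.

In (G) we may add a constant to all weights of $E$ and subtract it from all weights of $W$.

**Proposition 3.2.** *Every special frame is standard.*

This is proved in §§4–5. Here we deduce Theorem 3.1 from it.

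Let $U_0\subset U$ be an affine neighbourhood of $f_0$ on which the reduced monomials form a basis of $R^f$. For $f\in U_0$ we identify $R^f$ with $R$ as a graded vector space. Let $\mathcal Z\subset U_0\times\operatorname{Gr}(w,R_d^{\oplus N})$ be the closed subscheme of pairs $(f,W)$ such that $a_ia'_j=a_ja_i'$ in $R^f_{2d}$ for all $a,a'\in W$. Put
$$W_0=\{(x_1h,\dots,x_Nh):h\in R_{d-1}\}.$$

**Lemma 3.3.** *Every point $(f,W)$ of $\mathcal Z$ in a Euclidean neighbourhood of $(f_0,W_0)$ has the form $W=\{(\ell_1h,\dots,\ell_Nh):h\in R^f_{d-1}\}$ for a basis $(\ell_i)$ of $V$.*

*Proof.* This formula defines a morphism $U_0\times\mathrm{PGL}_N\to\mathcal Z$, and the morphism is injective. Indeed, if $(\ell_i)$ and $(\ell'_i)$ give the same subspace, then $\ell_j\ell'_i-\ell_i\ell_j'$ kills $R^f_{d-1}$. So it vanishes in $R^f_2$ by (M), and $\ell_i'=c\ell_i$ by (K1).

It therefore suffices to show that the fibre of $\mathcal Z$ over $f_0$ has tangent space of dimension at most $N^2-1$ at $W_0$. Then $\mathcal Z$ is smooth of dimension $\dim U_0+N^2-1$ at $(f_0,W_0)$, and our injective morphism is open there.

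A tangent vector is represented by a linear map $(\xi_i):R_{d-1}\to R_d^{\oplus N}$, taken modulo maps with values in $W_0$. The linearized equations say that $\eta_{ij}=x_j\xi_i-x_i\xi_j$ satisfies $\eta_{ij}(h)h'=\eta_{ij}(h')h$. By Lemma 2.2, $\eta_{ij}$ is multiplication by some $q_{ij}\in R_2$.

The identity $x_l\eta_{ij}+x_i\eta_{jl}+x_j\eta_{li}=0$, together with (M) and (K2), gives $q_{ij}=x_j\ell_i-x_i\ell_j$ with $\ell_i\in V$. By (K1), $(\xi_i(h)-\ell_ih)_i\in W_0$ for all $h$. So the tangent space is a quotient of $V^{\oplus N}/\mathbb C(x_1,\dots,x_N)$. ∎

*Proof of Theorem 3.1, given Proposition 3.2.* Let $\mathbb G$ be the $\mathrm{SL}_k$-semistable locus of $\operatorname{Gr}(w,\mathbb C^k\otimes R_d)$. Let $\mathcal X$ be the variety of triples $(f,W,E)$ such that $f\in U_0$, $W\in\mathbb G$, and $(E,W)$ is a frame of $R^f$ with $E$ containing the $k$ coordinate projections. It is closed in a Grassmann bundle over $U_0\times\mathbb G$. Every admissible frame occurs in it, up to isomorphism.

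The nonstandard triples form an $\mathrm{SL}_k$-invariant constructible set. Let $\mathcal Y$ be its closure, which is the same in the Zariski and Euclidean topologies.

A local choice of basis of $E$ maps $\mathcal X$ to $\mathcal Z$. So Lemma 3.3 shows that no standard triple over $f_0$ lies in $\mathcal Y$. Hence the fibre $\mathcal Y_0$ over $f_0$ consists exactly of the nonstandard triples over $f_0$. In particular it is $T$-invariant.

The image of $\mathcal Y$ in $U_0\times\mathbb G$ is closed and invariant. Its image in the good quotient $U_0\times(\mathbb G/\!/\mathrm{SL}_k)$ is therefore closed [MFK]. Since $\mathbb G/\!/\mathrm{SL}_k$ is projective, the image of $\mathcal Y$ in $U_0$ is closed. It remains to show that $\mathcal Y_0=\emptyset$.

Suppose not, and let $Y\subset\mathbb G$ be the image of $\mathcal Y_0$. The torus $T$ has a fixed point in the projective variety $Y/\!/\mathrm{SL}_k$. This point corresponds to a closed $\mathrm{SL}_k$-orbit $O\subset Y$ that is stable under $T$.

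Condition (B) is the vanishing of the moment map for $\mathrm{SU}(k)$. By the Kempf–Ness theorem [KN], the points of $O$ satisfying (B) form a single $\mathrm{SU}(k)$-orbit. The compact torus $T_c\subset T$ preserves this orbit. Choose $W$ in it.

The stabilizer of $W$ in $T_c\times \mathrm{SU}(k)$ surjects onto $T_c$, and so does a maximal torus of the stabilizer. After a unitary change of basis, this maximal torus acts diagonally on $\mathbb C^k$. Its complexification $T'$ fixes $W$. So $T'$ has a fixed point $E$ in the nonempty projective fibre of $\mathcal Y_0$ over $W$.

Grading by the characters of $T'$, we obtain a special frame that is not standard. This contradicts Proposition 3.2. ∎

## 4. Proof of Proposition 3.2 for cubics

Here $k=N\ge9$, $w=\binom N2$ and $r_4=\binom N4$. The monomials $x^\rho$ of $R_3$ are indexed by the triples $\rho\subset\{1,\dots,N\}$. We view $\Pi$ as a block matrix with $N\times N$ blocks $\Pi(\rho,\tau)$, and use Hilbert–Schmidt norms. Condition (B) reads
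$$\sum_\rho\Pi(\rho,\rho)=\frac wNI.$$

### Step 1. A sharp rank inequality

Let $(u_\alpha)$ be an orthonormal basis of $W$. Let $G$ be the Gram matrix of the vectors $(x^\rho\cdot y_iu_\alpha)_\alpha\in R_6^{\oplus w}$, indexed by the pairs $(i,\rho)$, with the monomials of $R_6$ orthonormal. By (F2), $\operatorname{rank}G\le\binom N4$. Expanding the inner products gives $G=\mathcal K\Pi$, where
$$(\mathcal KX)(\rho',\tau')=\sum_{(\rho,\tau):\ \rho\sqcup\rho'=\tau\sqcup\tau'}X(\rho,\tau).$$

Recall the Kneser graph: its vertices are the $m$-subsets of an $n$-set, with $n>2m$, and disjoint subsets are adjacent. Its eigenvalues are $(-1)^j\binom{n-m-j}{m-j}$ for $0\le j\le m$ [Lo]. The eigenspace for $j=0$ consists of the constants. For $m\ge1$, the eigenspaces for $j=0,1$ together consist of the functions $C\mapsto\sum_{a\in C}b_a$.

Fix disjoint $p$-sets $P,Q$, with $0\le p\le3$. Consider the block matrices supported on the pairs $(C\sqcup P,C\sqcup Q)$. The operator $\mathcal K$ sends them to those supported on the pairs $(C'\sqcup Q,C'\sqcup P)$. On functions of $C$, it acts as the Kneser adjacency operator with $n=N-2p$ and $m=3-p$.

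Collect the eigenspaces with $p+j=s$. This gives an orthogonal decomposition $\bigoplus_{s=0}^3\mathcal V_s$ of the space of block matrices. The operator $\mathcal K$ preserves $\mathcal V_s$ and multiplies norms on it by
$$\lambda_s=\binom{N-3-s}{3-s},\qquad\lambda_0>\lambda_1>\lambda_2>\lambda_3,\qquad \frac{\lambda_1}{\lambda_0}=\frac3{N-3}.$$

We have $\|\Pi\|^2=w$. By (B), the component of $\Pi$ in $\mathcal V_0$ is $\theta$ times the identity, where
$$\theta=\frac{w}{N\binom N3}=\frac3{N(N-2)}.$$
This component has squared norm $w\theta$. Therefore
$$\|G\|^2\le w\big(\lambda_0^2\theta+\lambda_1^2(1-\theta)\big)=\frac{12\,\lambda_0^2\,w}{(N-2)(N-3)}.$$
Also $\operatorname{tr}G=\lambda_0w$. By Cauchy–Schwarz,
$$\operatorname{rank}G\ge\frac{(\operatorname{tr}G)^2}{\|G\|^2}\ge\frac{w(N-2)(N-3)}{12}=\binom N4 .$$
So equality holds throughout. It follows that $\Pi\in\mathcal V_0\oplus\mathcal V_1$, and that all nonzero eigenvalues of $G$ are equal.

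### Step 2. The equality case

Put $\Pi'=(N-2)\Pi$ and $G'=(N-2)G/\lambda_1$. Then $\Pi'^2=(N-2)\Pi'$. Since $\operatorname{tr}G'=4\binom N4$, we also have $G'^2=4G'$.

Because $\Pi\in\mathcal V_0\oplus\mathcal V_1$, there are Hermitian matrices $D_a$, and matrices $B_{ab}=B_{ba}^*$ for $a\ne b$, such that
$$\Pi'(\rho,\rho)=D_\rho:=\sum_{a\in\rho}D_a,\qquad \Pi'(C\sqcup a,C\sqcup b)=B_{ab}.$$
All other blocks vanish. Condition (B) gives $\sum_aD_a=I$. Applying $\mathcal K$, we find
$$G'(\rho,\rho)=I-D_\rho,\qquad G'(C\sqcup b,C\sqcup a)=B_{ab},$$
and again all other blocks vanish.

We claim that **$B_{ab}\ne0$ for all $a\neq b$.** Put
$$F(\rho)=\sum_{a\in\rho,\ b\notin\rho}\big(\|B_{ab}\|^2-\operatorname{tr}(D_aD_b)\big).$$
Take the trace of the $(\rho,\rho)$ block in each of the two quadratic equations. This gives
$$F(\rho)=(N-3)\operatorname{tr}D_\rho,\qquad F(\rho)=3(N-\operatorname{tr}D_\rho).$$
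Hence $F(\rho)=3(N-3)$.

Set $c_{ab}=\|B_{ab}\|^2-\operatorname{tr}(D_aD_b)-1$ and $c_a=\sum_{b\ne a}c_{ab}$. For every triple $\rho$,
$$0=2\sum_{a\in\rho,\ b\notin\rho}c_{ab}=\sum_{\{a,b\}\subset\rho}(c_a+c_b-4c_{ab}).$$

A function on the edges of a complete graph on five vertices vanishes if its sum over every triangle is zero. Indeed, its total sum is then zero. Adding the three triangles through an edge and the triangle disjoint from it gives the total sum plus twice the value on that edge.

Thus $4c_{ab}=c_a+c_b$. Summing over $b\neq a$ gives $(6-N)c_a=\sum_bc_b$. As $N\ge9$, this forces all $c_a$ to vanish. Hence
$$\|B_{ab}\|^2=1+\operatorname{tr}(D_aD_b).\tag{4.1}$$

For a unit vector $v$, put $z_a=\langle D_av,v\rangle$. These numbers have sum $1$. The sum of any three of them is nonnegative, because $D_\rho$ is a diagonal block of a positive semidefinite matrix. Averaging over the triples that contain $b$ but not $a$ gives
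$$(N-4)z_b\ge-2(1-z_a).$$
If $z_az_b<0$, we may assume $z_a>0$, and then
$$z_az_b\ge-\frac{2z_a(1-z_a)}{N-4}\ge-\frac1{2(N-4)}.$$
Summing over an orthonormal eigenbasis of $D_a$, we get
$$\operatorname{tr}(D_aD_b)\ge-\frac N{2(N-4)}>-1,$$
since $N\ge9$. By (4.1), the claim follows.

### Step 3. The weights

Give $v_i\otimes x^\rho$ the weight $\sum_{a\in\rho}\varepsilon_a-\chi_i$. By (G), $\Pi$ preserves weights. So a nonzero $(i,j)$ entry of $B_{ab}$ forces $\chi_i-\chi_j=\varepsilon_a-\varepsilon_b$.

By the claim, all $N(N-1)$ roots $\varepsilon_a-\varepsilon_b$ occur among the $N(N-1)$ differences $\chi_i-\chi_j$ with $i\neq j$. So every such difference is a root.

Any two of the $N-1$ roots $\chi_i-\chi_1$ therefore share their positive term or their negative term. Hence they all share the same positive term, or all share the same negative term. After shifting the grading and renumbering the $y_i$, either $\chi_i=-\varepsilon_i$ for all $i$, or $\chi_i=\varepsilon_i$ for all $i$.

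In the first case, the nonzero entry of $B_{ab}$ is the $(b,a)$ entry. Then $W$ has a nonzero vector of weight $\sum_{c\in C\cup\{a,b\}}\varepsilon_c$ for every $4$-set $C\cup\{a,b\}$. This is impossible, since $\binom N4>w$.

In the second case, the only nonzero entry of $B_{ab}$ is the $(a,b)$ entry, say $t_{ab}$. For each $2$-set $C$, the space $W$ then contains a unit vector
$$u_C=\sum_{a\notin C}\gamma_{a,C}\,v_a\otimes x_ax^C .$$
These $w$ vectors form an orthonormal basis of $W$. Hence $(N-2)\gamma_{a,C}\overline{\gamma_{b,C}}=t_{ab}\neq0$.

Consequently $\gamma_{a,C}/\gamma_{a',C}=t_{ab}/t_{a'b}$ for any $b\notin C\cup\{a,a'\}$. Any two choices of $C$ admit a common $b$, so this ratio does not depend on $C$. The ratios satisfy the cocycle relation, as one sees by choosing $C$ disjoint from three given indices.

Thus $\gamma_{a,C}=\gamma_a\gamma'_C$ with nonzero constants $\gamma_a,\gamma'_C$. Then $y_au_C=(\gamma_ax_a)(\gamma'_Cx^C)$, and the frame is standard. ∎

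## 5. Proof of Proposition 3.2 for $d\ge4$

Put $\nu=\binom N2$ and $s_j=\dim S_j$, so that $w=s_{d-1}-N$.

### 5.1. Two counts of monomials

**Lemma 5.1.**

(a) *We have $w>s_{d-2}+2\nu>3\nu$.*

(b) *Let $A,B\subset R_d$ be spanned by monomials, with $AB=0$ and $\dim A+\dim B\ge w$. Then $\min(\dim A,\dim B)\le\nu$.*

*Proof.* (a) Note that $s_{d-2}\ge s_2>\nu$. If $d=4$, then $w=\nu(N+4)/3\ge4\nu$ and $s_2<2\nu$, which suffices.

If $d\ge5$, put $\mu=\binom{N+1}3=\nu(N+1)/3$. Then
$$s_{d-1}-s_{d-2}=\binom{N+d-3}{d-1}\ge3\mu.\tag{5.1}$$
Indeed, for $d=5$ the binomial coefficient equals $\mu(N+2)/4$, and $N\ge10$. For $d\ge6$ it is at least $\mu(N+2)(N+3)/20$, and $N\ge6$. Thus $w-s_{d-2}\geq(N+1)\nu-N>2\nu$.

(b) Order the reduced monomials of degree $d$ lexicographically. By the Clements–Lindström theorem [CL], among monomial subspaces $A\subset R_d$ of a given dimension, the initial segment minimizes $\dim AR_j$ for every $j$.

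Let $a(n)$ be the dimension of the annihilator in $R_d$ of the first $n$ monomials. The annihilator of $A$ in $R_d$ is $(AR_{\sigma-2d})^\perp$, so $\dim B\le a(\dim A)$.

Suppose that $\nu<\dim A\le\dim B$. Then $\dim B\geq w/2$. The first $\nu$ monomials span $x_1^eR_2$, whose annihilator is $x_1R_{d-1}$.

*Case $d=4$.* The first $\nu+N-2$ monomials span $x_1^2R_2+x_1x_2^2R_1$. Their annihilator is $x_1^2R_2+x_1x_2R_2$, of dimension $2\nu-1<w/2$. So $\dim A\le\nu+N-3$.

Monomial number $\nu+1$ is $x_1x_2^2x_3$. The annihilator of the first $\nu+1$ monomials is spanned by $x_1^2R_2+x_1x_2R_2$ and the monomials $x_1x_3^2x_j$ with $j\ge4$. So $\dim B\le2\nu+N-4$. Hence
$$\dim A+\dim B\le3\nu+2N-7<4\nu\le w,$$
a contradiction.

*Case $d\ge5$.* The first $\nu+\mu$ monomials span $x_1^{e-1}R_3$. Their annihilator is $x_1^2R_{d-2}$, of dimension $s_{d-2}-N$. This is less than $w/2$, because $s_{d-1}\ge2s_{d-2}$ when $N\ge d$. So $\dim A<\nu+\mu$.

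Monomial number $\nu+1$ is $x_1^{e-1}x_2^3$. A monomial annihilating the first $\nu+1$ monomials is either divisible by $x_1^2$, or equals $x_1x_2^{e-2}$ times a cubic monomial in $x_2,\dots,x_N$. So $\dim B\le s_{d-2}-N+\mu$. By (5.1),
$$\dim A+\dim B<s_{d-2}-N+3\mu\le w,$$
a contradiction. ∎

Let $H_0$ be the set of monomials $h$ of degree $d-1$ with $x_1h\ne0$ and $x_2h\ne0$ in $R$. Then $|H_0|=w-2(N-1)$. For a reduced monomial $M$, put
$$H(M)=\{h\in H_0:Mh\ne0\}.$$

**Lemma 5.2.** *Let $M$ be a reduced monomial of degree at most $2d-1$, divisible by $x_1$ or by $x_2$.*

(a) *If $(d,N)\ne(4,8)$, then $|H(M)|>(N-1)(N-2)$.*

(b) *If $(d,N)=(4,8)$, then $|H(M)|\ge22$, and $|H(M)|\geq40$ when $\deg M=5$. If $M\neq M'$ are reduced of degree $5$, and both are divisible by $x_1$ or both by $x_2$, then $|H(M)\cup H(M')|\ge44$.*

*Proof.* Let $\Delta(b)$ be the number of degree $d-1$ divisors of the monomial $x^b$. We use Movasati's compression argument [Mo]. Replacing two entries $1\le p\le q$ of $b$ by $p-1,q+1$ does not increase $\Delta(b)$. This follows from the identity
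$$(1+\dots+z^p)(1+\dots+z^q)-(1+\dots+z^{p-1})(1+\dots+z^{q+1})=z^p+\dots+z^q.$$

We may assume $x_1\mid M$. Write $M=\prod x_a^{M_a}$. Then $H(M)$ is the set of degree $d-1$ divisors of $x^b$, where
$$b_a=e-M_a\quad(a\ne2),\qquad b_2=\min(e-M_2,\,e-1).$$
Write $\sigma-e-\deg M=ne+t$ with $0\le t<e$. If $M_2=0$, compress the entries other than $b_2$. If $M_2>0$, compress all entries. In both cases
$$|H(M)|\ge\Delta(e-1,\underbrace{e,\dots,e}_{n},t).\tag{5.2}$$
For the bounds that allow any degree up to $2d-1$, we may replace $M$ by a reduced multiple of degree $2d-1$.

*Case $d=4$.* If $\deg M$ is odd, then $t=1$, and the right side of (5.2) is $\binom{n+2}3+n(n+1)$. For $\deg M=7$ we have $n=N-5$.

If $N\geq12$, then $n(n+1)>36$, so the bound exceeds $(n+4)(n+3)=(N-1)(N-2)$. If $N=8$, the bound is $22$ in degree $7$ and $40$ in degree $5$.

Now let $N=8$, and let $M\ne M'$ have degree $5$ and be divisible by $x_1$. Their exponents differ at some index $a\ne2$, so we may assume $b'_a>b_a$. The entries of $b'$ sum to at least $10$, so at least four entries other than $b'_a$ are positive. Multiply $x_a^{b'_a}$ by the squarefree monomials of degree $3-b'_a$ in four such variables. This gives at least four elements of $H(M')\setminus H(M)$, and proves (b).

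*Case $d\ge5$.* For $\deg M=2d-1$ we have $n=N-4$ and $t=e-3$. Ignoring the last entry in (5.2) gives
$$|H(M)|\ge\binom{N+d-5}{d-1}-(2N-7).$$
For $N\ge8$ the binomial coefficient is at least $\binom N4\ge N(N-1)$, which suffices.

Two cases remain. For $d=N=7$ the bound is $77>30$. For $d=N=6$, (5.2) gives $\Delta(3,4,4,1)=30>20$. ∎

### 5.2. The semistable pencil

Let $(E,W)$ be a special frame, and put $L=\langle y_1,y_2\rangle$. Condition (F1) implies
$$(E\cdot\ker y)\,(yW)=0\qquad\text{for all }y\in E.\tag{5.3}$$

Let $z\in L$ be nonzero and homogeneous. By (3.1), $\dim\ker z\le w/2$ and $\dim (L\cdot\ker z)=\dim\ker z$. Lemma 5.1(b), applied to $L\cdot\ker z$ and $zW$, gives
$$\dim\ker z\le\nu.\tag{5.4}$$

Put $K_i=\ker y_i$. The weight spaces of $R_d$ have dimension at most one. So each weight space of $W$ either lies in $K_1\oplus K_2$, or is a line on which both $y_1$ and $y_2$ are nonzero. Let $W'$ be the sum of these lines. Then
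$$W=K_1\oplus K_2\oplus W',\qquad\dim W'\ge w-2\nu>s_{d-2}.\tag{5.5}$$

**The weights $\chi_1$ and $\chi_2$ are distinct.** Suppose they are equal. Then every element of $L$ is homogeneous, and each weight line of $W'$ is killed by a unique point $z\in\mathbb P(L)\setminus\{y_1,y_2\}$. Group these lines accordingly, as $W'=\bigoplus_z W^z$.

The monomial spaces $LK_1$, $LK_2$ and $LW^z$ have the same dimensions as $K_1$, $K_2$ and $W^z$. By (5.4), each of these dimensions is at most $\nu$. By (5.3), any two members of this list annihilate each other. They involve pairwise disjoint sets of monomials, except possibly for the pair $LK_1,LK_2$.

Start with $A=LK_1$, and add spaces $LW^z$ one at a time until $\dim A>\nu$. Let $B$ be the sum of $LK_2$ and the remaining spaces. Then $\dim A\le2\nu$, so $\dim B=w-\dim A>\nu$. This contradicts Lemma 5.1(b).

**Their difference is a root.** Since $W'\ne0$, the difference $\chi_2-\chi_1$ lies in $\mathbb Z^N$ and has coordinate sum zero. If its negative part had degree at least two, then $y_1W'$ would consist of multiples of a fixed quadratic monomial. This would give $\dim W'\le s_{d-2}$, contrary to (5.5).

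After renumbering the variables and shifting the grading, we may therefore assume $\chi_1=\varepsilon_1$ and $\chi_2=\varepsilon_2$. Then $W'$ has a basis $(u_h)_{h\in H}$ for some $H\subset H_0$, where $u_h$ has the weight of $h$. For $i=1,2$, the element $y_iu_h$ is a nonzero multiple of $x_ih$. By (5.4), the number of missing monomials satisfies
$$\delta:=|H_0\setminus H|=\dim K_1+\dim K_2-2(N-1)\le(N-1)(N-2).$$

**Lemma 5.3.** *Let $M$ be a reduced monomial of degree at most $2d-1$, divisible by $x_1$ or by $x_2$. Then $Mh\ne0$ for some $h\in H$.*

*Proof.* This follows from Lemma 5.2(a) unless $(d,N)=(4,8)$. In that case we know $\delta\le42$, and by Lemma 5.2(b) it suffices to prove $\delta\le21$.

For $i=1,2$, let $\mathcal B_i$ be the set of monomials in $LK_i$. Thus $|\mathcal B_i|=\dim K_i$. Call $m\in\mathcal B_i$ *exceptional* if $x_im\ne0$. For such an $m$, (5.3) shows that $H(x_im)$ is disjoint from $H$. Since $44>42$, Lemma 5.2(b) shows that each $\mathcal B_i$ has at most one exceptional element.

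The other elements of $\mathcal B_i$ are divisible by $x_i^2$. At most seven of them are divisible by $x_1x_2$. The rest form a set $x_i^2Q_i$, where $Q_i$ is a subset of the set $Q$ of the $21$ quadratic monomials in $x_3,\dots,x_8$.

By (5.3), $\mathcal B_1\mathcal B_2=0$, so $Q_1Q_2=0$. Let $\pi$ be the permutation of $Q$ that fixes the squarefree monomials and permutes the six squares cyclically. Then $q\pi(q)\ne0$ for all $q\in Q$. Hence $\pi(Q_1)\cap Q_2=\emptyset$, and $|Q_1|+|Q_2|\le21$.

It follows that $\delta$ is at most $21$ plus the number of exceptional elements. In particular $\delta\le23<40$. By Lemma 5.2(b) there are then no exceptional elements, and so $\delta\le21$. ∎

### 5.3. The whole frame

Consider the graded subspace
$$E'=\{y\in E: x_1\cdot yW=x_2\cdot yW=0\}.$$
It contains neither $y_1$ nor $y_2$. Let $y\in E\setminus E'$ be homogeneous.

**The weight of $y$ is some $\varepsilon_j$.** Choose a homogeneous $u\in W$ and $i\in\{1,2\}$ such that $m=yu$ is a monomial with $x_im\ne0$. Fix an index $a$. The reduced monomial $\operatorname{lcm}(x_im,x_a^e)$ has degree at most $2d-1$. So Lemma 5.3 gives $h\in H$, not involving $x_a$, with $x_imh\ne0$. By (F1),
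$$(yu_h)(y_iu)=(yu)(y_iu_h)\ne0.$$
Thus $yu_h\ne0$. It follows that the weight of $y$ lies in $\mathbb Z^N$, has coordinate sum $1$, and has nonnegative $a$-th coordinate. Since $a$ was arbitrary, the weight is some $\varepsilon_j$. We have also shown that $y$ is nonzero on $W'$.

**The coefficients of $y$ are constant.** Choose $i\in\{1,2\}\setminus\{j\}$, and put $H_j=\{h\in H:x_jh\ne0\}$. For $h\in H\setminus H_j$ we have $yu_h=0$, for weight reasons. For $h\in H_j$ we have $x_ix_jh\neq0$, and we write
$$yu_h=c_hx_jh,\qquad y_iu_h=c'_hx_ih.$$
By (F1), $c_h/c'_h=c_{h'}/c'_{h'}$ whenever $x_ix_jhh'\ne0$.

If $h,h'\in H_j$ are coprime, this product is nonzero. Otherwise $x_ix_j\operatorname{lcm}(h,h')$ is reduced of degree at most $2d-1$. Lemma 5.3 then gives $h''\in H_j$ with $x_ix_jhh''\neq0$ and $x_ix_jh'h''\ne0$. In both cases $c_h/c'_h=c_{h'}/c'_{h'}$.

Apply this first to $y=y_2$. After rescaling $y_2$ and the $u_h$, we get $y_1u_h=x_1h$ and $y_2u_h=x_2h$. Then every homogeneous $y\in E\setminus E'$ has some weight $\varepsilon_j$ and satisfies
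$$yu_h=c\,x_jh\quad\text{for all }h\in H,\qquad\text{with a constant }c\neq0.\tag{5.6}$$

Given two such elements of the same weight, a nontrivial linear combination of them vanishes on $W'$, and hence lies in $E'$. So the weights of $E/E'$ are distinct elements of $\{\varepsilon_1,\dots,\varepsilon_N\}$.

**The space $E'$ is zero.** Its elements take values in the ideal $(x_1^ex_2^e)$. For $d\ge5$ this ideal is zero in degree $d$.

Let $d=4$, and suppose $E'\ne0$. Choose homogeneous $y'\in E'$ and $u\in W$ with $y'u=x_1^2x_2^2$. The map $y'$ vanishes on every weight space other than that of $u$.

Suppose some homogeneous $y\notin E'$ has weight $\varepsilon_j$ with $j\ge3$. Lemma 5.3 gives $h\in H$ with $x_1^2x_2^2x_jh\ne0$. Applying it again to $\operatorname{lcm}(x_1^2x_2^2x_j,x_a^2)$, where $x_a\mid h$, gives a second such $h$. For at least one of the two, $y'u_h=0$. For this $h$,
$$0\ne(y'u)(yu_h)=(y'u_h)(yu)=0,$$
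which is absurd.

Hence $\dim E'=N-2$. The restriction of the map in (F2) to $E'\otimes R_4$ then has rank $(N-2)\dim(x_1^2x_2^2R_4)$. Counting reduced monomials gives
$$\dim(x_1^2x_2^2R_4)=\frac{(N-2)(N-3)(N^2+3N-16)}{24},\qquad r_5=\frac{N(N-1)(N-2)(N^2+13N+12)}{120}.$$
The ratio of this rank to $r_5$ is
$$5\cdot\frac{N-2}N\cdot\frac{N-3}{N-1}\cdot\frac{N^2+3N-16}{N^2+13N+12}.$$
It equals $540/504$ for $N=8$, and each fraction increases with $N$. This contradicts (F2). Therefore $E'=0$.

**Conclusion.** By (5.6), $E$ has a basis $y_1,\dots,y_N$, with $y_j$ of weight $\varepsilon_j$ and $y_ju_h=x_jh$ for all $h\in H$.

Let $u\in W$ be homogeneous. By (F1), the element $x_j(y_iu)-x_i(y_ju)$ annihilates every $h\in H$. It is a scalar multiple of a monomial $M$ of degree $d+1$. If it were nonzero, Lemma 5.3 applied to $\operatorname{lcm}(M,x_1)$ would give a contradiction. So it is zero.

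By (K1), there is a linear map $\beta:W\to R_{d-1}$ with $y_ju=x_j\beta(u)$ for all $j$ and $u$. It is injective because $K_1\cap K_2=0$, and hence bijective. The frame is standard. ∎

This completes the proof of Proposition 3.2, and therefore of Theorem 3.1.

## 6. Proofs of the main theorems

### Proof of Theorem A

Take $U^\circ$ from Theorem 3.1. Put $W=R^g_{d-1}$, and let $E$ consist of the maps $h\mapsto\phi_1(\ell h)$ for $\ell\in V$. By Lemma 2.1, $\dim E=N$.

Condition (F1) follows from the compatibility of $\phi_1$ and $\phi_2$. The map in (F2) factors through $R^g_{d+1}$, so (F2) holds. By Lemma 2.1, every $k$-dimensional subspace of $E$ satisfies (3.1).

Thus $(E,W)$ is an admissible frame of $R^f$, and so it is standard. This means that
$$\phi_1(\ell h)=\alpha(\ell)\beta(h)$$
for some $\alpha\in \mathrm{GL}(V)$ and some isomorphism $\beta:R^g_{d-1}\to R^f_{d-1}$. After changing variables in $g$, we may assume $\alpha=\mathrm{id}$.

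Let $\beta_d:S_d\to R^f_d$ and $\beta_{d-1}:S_{d-1}\to R^f_{d-1}$ be the maps induced by $\phi_1$ and $\beta$. For $j=d-1$ we have
$$\beta_{j+1}(x_ip)=x_i\beta_j(p)\qquad(p\in S_j).\tag{6.1}$$
If (6.1) holds for some $j\ge1$, then $x_i\beta_j(x_lp)=x_l\beta_j(x_ip)$ for all $p\in S_{j-1}$. By (K1), there is then a linear map $\beta_{j-1}:S_{j-1}\to R^f_{j-1}$ for which (6.1) holds with $j-1$ in place of $j$.

Descending to degree zero, we find that $\beta_d$ is the natural projection multiplied by the constant $\beta_0(1)\neq0$. The constant can be absorbed by rescaling the variables. In particular $J^g_d=J^f_d$.

By (M), $J_{d-1}=\{p\in S_{d-1}:Vp\subset J_d\}$ for both ideals. Hence $J^g=J^f$. Finally, two forms of degree $d$ with the same Jacobian ideal are projectively equivalent, by the homogeneous Mather–Yau theorem [Do, Proposition 1.1]. ∎

### Proof of Theorem B

We follow the usual passage from variational to generic Torelli; see [CDT] and [V3, §1.1].

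By Griffiths' theorem [Gr, CG],
$$H^{N-2-q,q}_{\rm prim}(X_f)\cong R^f_{(q+1)d-N}.$$
With suitable normalizations, the derivative of the period map in the direction $P\in S_d$ is multiplication by $P$. Since $d\mid N$, the first three nonzero Hodge pieces are $R^f_0$, $R^f_d$ and $R^f_{2d}$.

Consider the triples $(f,g,\psi)$, where $\psi:H^{N-2}_{\rm prim}(X_g,\mathbb Q)\to H^{N-2}_{\rm prim}(X_f,\mathbb Q)$ is an isomorphism of Hodge structures. By the theorem of Cattani, Deligne and Kaplan [CDK], they form a countable union of irreducible algebraic varieties $Z$, each finite over $U\times U$. Along each $Z$, the isomorphism $\psi$ is flat.

A very general $f$ lies only in the images of those $Z$ that dominate the first factor. Fix such a $Z$. At a general point $(f,g,\psi)$, the variety $Z$ is smooth, the first projection is a submersion, and $f\in U^\circ$.

The map $\psi$ induces isomorphisms $\psi_j:R^g_{jd}\to R^f_{jd}$. Multiply them all by one scalar so that $\psi_0(1)=1$. If a tangent vector to $Z$ has image $(P,P')\in S_d\oplus S_d$, then flatness of $\psi$ gives
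$$\psi_{j+1}(P'Q)=P\,\psi_j(Q)\qquad(Q\in R^g_{jd}).$$

For $j=0$ this says $\psi_1(P')=P$. Since $P$ is arbitrary, the class of $P'$ ranges over all of $R^g_d$. For $j=1$ we then get
$$\psi_2(P'Q)=\psi_1(P')\psi_1(Q).$$
By Theorem A, $X_f$ and $X_g$ are projectively equivalent.

Thus the two morphisms from $Z$ to the moduli space of smooth hypersurfaces agree on a dense open set. This moduli space is a separated geometric quotient [MFK, Proposition 4.2], so they agree on all of $Z$. This proves the theorem. ∎
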